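\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathsf L}
\newcommand{\dd}{\mathfrak d}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lessapprox}
\newcommand{\mat}{{\rm mat}}
\newcommand{\dr}{{\rm dr}}
\DeclareMathOperator{\dv}{div}

\title[Ostwald ripening in a cross-diffusion Cahn--Hilliard system]{Ostwald ripening in a cross-diffusion Cahn--Hilliard system: derivation of the Lifshitz--Slyozov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
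We derive the Lifshitz--Slyozov theory of Ostwald ripening from Cahn--Hilliard dynamics in two space dimensions. The result covers a multicomponent system with cross-diffusion and degenerate mobility, and also the classical equation with logarithmic potential. The interface width and the volume fraction of the droplets tend to zero together, and the size of the system is arbitrary. Convergence holds for all times, through the extinction of droplets, and nothing is assumed about their shape at positive times. The main tool is a localized energy inequality which keeps droplets from splitting. As a consequence we obtain solutions that coarsen at the rate $t^{1/3}$, up to a logarithm, on arbitrarily long time intervals.
\end{abstract}

\maketitle

\section{Introduction}

After a mixture has separated, the minority phase often consists of many small droplets. The large ones then grow, while the small ones shrink and disappear. Lifshitz and Slyozov \cite{LS} and Wagner \cite{Wa} described this process, called Ostwald ripening, by a transport equation for the distribution of sizes. They predicted that the mean radius grows like $t^{1/3}$. Our goal is to derive the Lifshitz--Slyozov equation from Cahn--Hilliard dynamics in the plane.

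We do this for the model of Ehrlacher, Marino and Pietschmann \cite{EMP}, who constructed weak solutions and left the sharp-interface limit for later study. The volume fractions $u_0,\dots,u_n$ add up to one, species $i$ and $j$ exchange places at the rate $K_{ij}u_iu_j$, and the free energy is
\[
\int \sum_{i=0}^n u_i\ln u_i+\beta u_0(1-u_0)+\frac{\eps^2}{2}|\nabla u_0|^2\,dx .
\]
We fix $\beta>2$ and $K_{ij}>0$, and start from droplets with radii of order one at distances of order $\eps^{-1/2}$. At this spacing the droplets and the supersaturation around them hold comparable mass. We show that as $\eps\to0$ the radii obey
\[
\dot R=\frac{\mathsf k}{R}\Big(b\cdot\lambda-\frac\sigma R\Big),\qquad \partial_t(\Gamma\lambda+b\,\overline v)=M_*\Delta\lambda .
\]
Here $\lambda\in\R^n$ is the ambient chemical potential, $\overline v$ is the local area density of the droplets, and all coefficients are explicit.

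\subsubsection*{Sharp-interface limits of Cahn--Hilliard systems}
The Mullins--Sekerka problem was obtained formally from the Cahn--Hilliard equation by Pego \cite{Pe}. Convergence was proved in \cite{ABC} as long as the limit is smooth, and in \cite{Ch} for all times in a varifold sense. A weak--strong uniqueness principle for the limit is given in \cite{FHLS}. For a degenerate mobility, a Hele-Shaw limit is proved in \cite{KL} under an assumption of energy convergence. The formal limit of \cite{CEN} concerns a deep quench, which is a different regime from ours. In all these works the geometry is fixed while the interface width vanishes.

\subsubsection*{Mean-field theories of ripening}
The rigorous derivations known to us start from a sharp interface. Niethammer \cite{Ni} homogenized a model in which the particles are constrained to be balls with fixed centres. The closest earlier work is that of Niethammer and Otto \cite{NO}, who treated such a model in the plane, for systems of the size of the screening length. Larger systems in three dimensions are considered in \cite{NV}. Finitely many nearly round particles in the unconstrained Mullins--Sekerka flow are studied in \cite{AF,AFK}. The limit equation is well posed \cite{NP}, and its multicomponent version has been derived formally, see \cite{PV}.

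For the Cahn--Hilliard equation itself, the method of Kohn and Otto \cite{KO} shows that, on average in time, the energy cannot decay faster than $t^{-1/3}$; see \cite{CNO} for dilute mixtures. Matching bounds are known for the mean-field model \cite{Co}. We know of no earlier derivation of that model from a Cahn--Hilliard equation, even for two species and constant mobility.

\subsubsection*{Contribution and structure of the paper}
\begin{itemize}
\item[(a)] We pass from the diffuse interface to the Lifshitz--Slyozov equations in a single limit, for all times and for systems of any size (Theorem~\ref{main}).
\item[(b)] Roundness of the droplets is proved rather than imposed. The obstacle is that energy released in one place might deform a droplet elsewhere. We exclude this by an energy inequality localized around one droplet (Proposition~\ref{locen}).
\item[(c)] We show that the exponent $1/3$ is attained, up to a logarithm, on arbitrarily long time intervals (Corollary~\ref{cor}).
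\end{itemize}
The scaling and the role of logarithmic capacities come from \cite{NO}. The splitting of time according to the size of the dissipation is used in \cite{FHLS}. The local structure of interfaces is taken from Tonegawa \cite{To}.

The result has two restrictions. It is two-dimensional: we use that shapes relax faster than sizes by a logarithmic factor, which fails in three dimensions. For the degenerate mobility it concerns the weak solutions obtained by regularizing the mobility.

Section~\ref{s2} states the results. Section~\ref{s3} contains the estimates, Section~\ref{s4} treats a single droplet, and Section~\ref{s5} passes to the limit.

\section{Preliminaries and main result}\label{s2}

\subsection{Notation}
Let $\mathcal Z=\{u\in\R^n:u_i>0,\ \sum u_i<1\}$ and $\one=(1,\dots,1)$. For $u\in\mathcal Z$ put $\rho=\sum_{i=1}^nu_i=1-u_0$, $c_i=u_i/\rho$ and $m=\rho(1-\rho)$. Set
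\[
\ell=\eps^{-1/2},\qquad \LL=\ln\ell,\qquad \xi=\ell\sqrt\LL,\qquad X=x/\xi,\qquad \omega(X)=e^{-\sqrt{1+|X|^2}} .
\]
The length $\xi$ is the screening length. We write $\LL^{-1}f\rightharpoonup F$ if $\LL^{-1}\int f(x)\phi(X)\,dx\to\int F\phi\,dX$ for all $\phi\in C_c(\R^2)$.

The final time $T$ is arbitrary and fixed. Constants never depend on $\eps$, on the parameter $\delta$ below, or on the period. We write $A\la B$ if $A\le \LL^CB$ for small $\eps$. The \emph{logarithmic cutoff} around $y$ between $r$ and $r'$ equals $1$ on $B(y,r)$, vanishes outside $B(y,r')$, and is harmonic in between. Its Dirichlet integral is $2\pi/\ln(r'/r)$.

\subsection{The rescaled system}
Let $G(\rho)=\rho\ln\rho+(1-\rho)\ln(1-\rho)+\beta\rho(1-\rho)-G_0$, with $G_0$ such that $\min G=0$. Its zeros are $\rho_-<\rho_+$. We call them $\rho_\mat$ (matrix) and $\rho_\dr$ (droplets), in either order, and put $\theta=\rho_\dr-\rho_\mat$. Fix $\bar c_i>0$ with $\sum\bar c_i=1$. Up to an affine function, the bulk free energy is
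\[
W(u)=G(\rho)+\sum_{i=1}^nu_i\ln(c_i/\bar c_i)\ge0 .
\]
It vanishes exactly at $u^\mat=\rho_\mat\bar c$ and $u^\dr=\rho_\dr\bar c$, with positive definite Hessians. Put
\[
b=\theta\bar c,\qquad z=u-u^\mat,\qquad \varphi=(\rho-\rho_\mat)/\theta,\qquad \chi=1_{\{\varphi>1/2\}} .
\]
Then $|z-b\chi|^2\le CW(u)$. After a change of time unit the system of \cite{EMP} reads
\begin{equation}\label{sys}
\partial_tu=\LL\dv(M(u)\nabla\mu),\qquad \mu=\eps^{-1}W'(u)-\eps\Delta\rho\,\one ,
\end{equation}
with energy density $e=\frac\eps2|\nabla\rho|^2+\eps^{-1}W(u)$. Its mobility is $M=M_K$, where
\[
h\cdot M_K(u)h=\sum_{0\le i<j\le n}K_{ij}u_iu_j(h_i-h_j)^2,\qquad h_0:=0 .
\]
We consider two cases.
\begin{itemize}
\item[(M1)] $M$ is a fixed symmetric, Lipschitz, positive definite matrix function on $\overline{\mathcal Z}$. We put $\delta=1$ and $M_*=M(u^\mat)$.
\item[(M2)] $M=M_K+\delta I$ with any $0<\delta\le\eps$. We put $M_*=M_K(u^\mat)$.
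\end{itemize}
In both cases
\begin{equation}\label{mob}
M(u)\ \text{is comparable to}\ \operatorname{diag}(u)-u\otimes u+\delta I,\qquad |M(u)-M_*|\le C(|z|+\eps).
\end{equation}
The coefficients of the limit are
\[
\sigma=\int_{\rho_-}^{\rho_+}\sqrt{2G},\qquad \Gamma=W''(u^\mat)^{-1},\qquad \mathsf k=(b\cdot M_*^{-1}b)^{-1}.
\]
A disc of area $v$ has energy $\Phi(v)=2\sigma\sqrt{\pi v}$. The supersaturation is measured by $\lambda^\eps=\eps^{-1}\Gamma^{-1}(z-b\chi)$.

\subsection{Notion of weak solution and main result}
Solutions are periodic on $\R^2$. The period is arbitrary and may depend on $\eps$.

\begin{definition}
In case (M1) or (M2), a \emph{weak solution} is a function $u\in C([0,T];L^2)$, with values in $\mathcal Z$ almost everywhere, such that $\rho\in L^\infty H^1\cap L^2H^2$, $\mu\in L^2H^1$, and \eqref{sys} holds in distributions. An \emph{admissible solution} for $M=M_K$ is a limit in $C([0,T];H^{-1})$, as $\delta\to0$, of weak solutions for (M2) with the same initial datum.
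\end{definition}

\begin{proposition}\label{exist}
Let the initial datum be in $H^2$, with values in $\overline{\mathcal Z}$ and mean in $\mathcal Z$. Then weak solutions and admissible solutions exist. Admissible solutions are weak solutions in the sense of \cite[Definition~2.1]{EMP}.
\end{proposition}

\begin{definition}\label{prep}
Initial data are \emph{well prepared} if there are centres $x_a=\xi X_a$ with $|x_a-x_{a'}|\ge c_0\ell$ and areas $v_a^0=\pi R_a^2\le v_{\max}$ such that, at $t=0$:
\begin{itemize}
\item[(i)] $\int_{B(y,\ell)}e\le C$ and $\int_{B(y,\ell)}|\chi-\sum_a1_{B(x_a,R_a)}|\to0$, uniformly in $y$;
\item[(ii)] $\int_{B(x_a,\ell/\LL)}e-\Phi(v^0_a)\to0$, uniformly in $a$;
\item[(iii)] $\LL^{-1}\sum_a\delta_{(X_a,v_a^0)}$ converges vaguely to a measure $\nu$, the function $\lambda^\eps$ converges weakly in $L^2_{\rm loc}(dX)$ to some $\lambda^0\in C^2_b(\R^2)^n$, and $\LL^{-1}e\rightharpoonup\frac12\lambda^0\cdot\Gamma\lambda^0+\int\Phi(v^0)\,\nu(X,dv^0)$.
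\end{itemize}
\end{definition}

Since the centres are separated, $\nu=\nu(X,dv^0)\,dX$ has bounded density in $X$. One obtains such data by placing the optimal transition profile along each circle and adding $\eps\Gamma\lambda^0(X)$, cut off near the boundary of a large period cell.

For $\Lambda\in L^4(0,T)$ let $v[\Lambda,v^0]$ be the solution of
\begin{equation}\label{ode}
\dot v=2\pi\mathsf k\big(\Lambda-\Phi'(v)\big),\qquad v(0)=v^0,
\end{equation}
up to its first zero, continued by $0$. Given $\lambda(X,t)$, write $v(t;X,v^0)=v[b\cdot\lambda(X,\cdot),v^0](t)$. A bar over an expression in $v$ denotes its integral against $\nu(X,dv^0)$. The Lifshitz--Slyozov system is
\begin{equation}\label{LS}
\partial_t(\Gamma\lambda+b\,\overline v)=M_*\Delta\lambda\quad\text{in }\R^2\times(0,T),\qquad\lambda(0)=\lambda^0 .
\end{equation}
For data independent of $X$ it says that $\Gamma\lambda+b\overline v$ is constant. This is the classical model.

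\begin{theorem}\label{main}
Consider weak solutions for \emph{(M1)} or \emph{(M2)}, or admissible solutions for $M_K$, with well-prepared data. Then \eqref{LS} has exactly one bounded solution $\lambda$. It is continuous, and as $\eps\to0$ the following hold.
\begin{itemize}
\item[(a)] For every compact $\mathcal K\subset\R^2$,
\[
\frac1\LL\sum_{X_a\in\mathcal K}\ \sup_{t\le T}\Big|\int_{B(x_a,\sqrt\ell)}\varphi(t)\,dx-v(t;X_a,v_a^0)\Big|\to0 .
\]
\item[(b)] For every $t$, $\LL^{-1}\chi(t)\rightharpoonup\overline v(t)$, and $\lambda^\eps(t)\to\lambda(t)$ weakly in $L^2_{\rm loc}(dX)$.
\item[(c)] For every $t$, $\LL^{-1}e(t)\rightharpoonup\mathsf e(t):=\frac12\lambda\cdot\Gamma\lambda+\overline{\Phi(v)}$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
There are well-prepared data for which the limit $\mathsf e$ in \emph{(c)} is independent of $X$ and satisfies, for all $t\ge0$,
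\[
c\,(1+t)^{-1/3}\le\mathsf e(t)\le C\Big(\frac{\ln(2+t)}{1+t}\Big)^{1/3}.
\]
\end{corollary}

Until the last step of Section~\ref{s5} we work in case (M1) or (M2), with $\eps$ small.

\section{Estimates on weak solutions}\label{s3}

\subsection{Uniformly local bounds}
Put
\[
w=\eps^{-1}G'(\rho)-\eps\Delta\rho,\qquad\eta_i=\tfrac2\eps\big(\sqrt{c_i/\bar c_i}-1\big),\qquad\tilde\mu=w\one+\eta,\qquad\dd=\LL\,\nabla\mu:M(u)\nabla\mu .
\]
We have $c_i=\bar c_ie^{\eps(\mu_i-w)}$ and $\sum c_i=1$. Hence $w$ is a Lipschitz function of $\mu$, and $\nabla w=\sum c_i\nabla\mu_i$. Using \eqref{mob} we get
\begin{equation}\label{coer}
m|\nabla w|^2+\rho|\nabla\eta|^2+\delta|\nabla\mu|^2\le C\dd/\LL,\qquad \bar c\cdot\eta=-\tfrac\eps4\sum\bar c_i\eta_i^2 .
\end{equation}
For Lipschitz $\zeta$, equation \eqref{sys} gives
\begin{equation}\label{mass}
\Big|\frac d{dt}\int\zeta z\Big|\le C\sqrt\LL\int|\nabla\zeta|\sqrt\dd .
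\end{equation}
Fix $\kappa_0<\rho_-/2$ so small that $G''>0$ within distance $\kappa_0$ of $\rho_\pm$. The \emph{interface} is the set $\mathcal I=\{x:\operatorname{dist}(\rho,\{\rho_\pm\})\ge\kappa_0\}$.

\begin{lemma}
Let $\zeta\ge0$ be of class $C^{1,1}$ and let $\psi$ be Lipschitz, both decaying exponentially with their derivatives. Then $\int\zeta e$ is absolutely continuous, and for almost every $t$
\begin{gather}
\frac d{dt}\int\zeta e+\int\zeta\dd=\mathcal P_\zeta+\mathcal Q_\zeta,\label{id}\\
\mathcal P_\zeta=-\LL\int\mu\cdot M\nabla\mu\cdot\nabla\zeta,\qquad\mathcal Q_\zeta=\LL\eps\int\one\cdot M\nabla\mu\cdot\nabla(\nabla\zeta\cdot\nabla\rho),\notag\\
\int\psi^2\Big(\eps^3|D^2\rho|^2+\eps\frac{|\nabla\rho|^2}m\Big)\le C\int\big(\psi^21_{\mathcal I}+\eps^2|\nabla\psi|^2\big)\eps|\nabla\rho|^2+C\eps^3\int\psi^2\dd .\label{ell}
\end{gather}
\end{lemma}

\begin{proof}
We periodize $\zeta$ and, by linearity, assume it positive. The functional $\int\zeta(e+\beta\rho^2/\eps)$ is convex and lower semicontinuous on $H^{-1}$. It has the subgradient $\zeta\mu-\eps(\nabla\zeta\cdot\nabla\rho)\one+2\beta\eps^{-1}\zeta\rho\one$, which lies in $L^2H^1$. The chain rule for convex functionals \cite[Lemme~3.3]{Br} gives \eqref{id}.

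For \eqref{ell}, take a difference quotient of the equation defining $w$. Multiply by $\eps^2\psi^2$ times the difference quotient of $\rho$, and pass to the limit with Fatou's lemma. Then use $G''\ge c/m-C1_{\mathcal I}$, Young's inequality and \eqref{coer}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exist}]
Here $\eps$ is fixed. The construction of the time-discrete solutions in \cite[Theorem~3.1]{EMP} uses only that the mobility is Lipschitz and nonnegative, and it applies on a torus. Let $\tau$ be the time step. The discrete energy inequality bounds $\rho$ in $L^\infty H^1$, $\nabla\mu$ in $L^2$, and $\sqrt\tau\mu$ in $L^2H^2$. So the mean of $u$ moves by $O(\sqrt\tau)$. Testing the definition of $\mu$ with $u$ minus its mean bounds $W'(u)$ in $L^2L^1$, hence $\mu$ in $L^2H^1$. The estimates \eqref{coer} and \eqref{ell} bound $\rho$ in $L^2H^2$ and $\sqrt{u_i}$ in $L^2H^1$; the explicit concave term only adds $C\|\nabla\rho\|_{L^2}^2$ at the previous step. The discrete Aubin--Lions lemma now gives convergence almost everywhere to a weak solution.

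The bounds on $\rho$ and $\sqrt{u_i}$ are uniform in $\delta$. So is the resulting bound on $\sqrt m\,\nabla\Delta\rho$ in $L^2$, and $\delta\nabla\mu\to0$ in $L^2$. These are the bounds of \cite[Lemma~4.4]{EMP}, so the passage to the limit in \cite[Section~5]{EMP} applies as $\delta\to0$.
\end{proof}

\begin{lemma}\label{uloc}
With $\omega_y=\omega((x-y)/\xi)$, we have for all $y$ and $t$
\begin{equation}\label{ul}
\int\omega_y\big(e+\chi+|z|^2\big)(t)+\int_0^T\!\!\int\omega_y\dd\le C\LL .
\end{equation}
Moreover, for every integrable weight $\zeta>0$ with $|\nabla\zeta|\le\zeta$ and almost every $t$,
\begin{equation}\label{crude}
\int\zeta\big(\mu\cdot M\mu+\eps^2|D^2\rho|^2+|\nabla\rho|^2\big)\le C\eps^{-1}\int\zeta e+C\int\zeta\dd .
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{crude} at times when every unit square has energy at most $c/\eps$. The terms in $\rho$ are bounded by \eqref{ell}. The function $W'\cdot(\operatorname{diag}u-u\otimes u)W'$ is bounded on $\mathcal Z$ and vanishes quadratically at the wells, so it is at most $CW$. This handles the degenerate part of $M$. For the part $\delta I$, note that $u$ is close to a well on half of each unit square, and that $|\mu|^2\le CW/\eps^2+C\eps^2|\Delta\rho|^2$ there. Poincar\'e's inequality and \eqref{coer} conclude.

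Since $\sqrt\LL/\xi=\sqrt\eps$, estimate \eqref{crude} gives
\[
|\mathcal P_{\omega_y}|+|\mathcal Q_{\omega_y}|\le\frac12\int\omega_y\dd+C\int\omega_ye .
\]
By (i) and Gronwall's lemma, the terms $e$ and $\dd$ in \eqref{ul} are bounded as long as the condition on unit squares holds. As $\LL\ll1/\eps$, by continuity it holds up to time $T$. Finally, \eqref{mass} gives $|\int\omega_y\varphi|\le C\LL$, and $\int\omega_y|z-b\chi|\le C\xi\sqrt{\eps\LL}=C\LL$. This bounds $\chi$, and $|z|^2\le C\chi+CW$.
\end{proof}

Let $\Omega=\{|X|\le\LL\}$, a disc of radius $\ell\LL^{3/2}$ in the variable $x$. Estimates stated on $\Omega$ also hold on any fixed multiple of it. By \eqref{ul}, $\int_\Omega(e+\chi+|z|^2)\la1$ at all times.

Tile the plane by squares $Q$ of side $\ell^{1/4}$, and put $\tilde e=\frac\eps2|\nabla\rho|^2+\eps^{-1}W1_{\{|z|>\ell^{-1/4}\}}$. At all times, for $0\le\psi\le1$ supported in $\Omega$,
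\begin{equation}\label{iso}
\Phi\Big(\int\psi^2\chi\Big)\le\int\psi e+\LL^C\big(\|\nabla\psi\|_\infty+\sqrt\eps\big),\qquad
\Big(\int_Q\chi\Big)^{1/2}\le C\int_Q\big(\tilde e+\ell^{-1/4}|z|^2\big).
\end{equation}
For the first inequality, apply $2\sqrt\pi\|f\|_{L^2}\le\|\nabla f\|_{L^1}$ to $f=\psi g$ with $g=\int_{\rho_\mat}^\rho\sqrt{2G}$, as in \cite{Mo}. Here $|\nabla g|\le e$, $|g|\le C|z|^2$ and $g^2\ge\sigma^2\chi-CW$. For the second, apply Sobolev's inequality on $Q$ to $\min\{1,(4\varphi-1)_+\}$.

\subsection{Good times}
Let $\gamma=10^{-3}$ and $D(t)=\int\omega(X/\LL)\,\dd\,dx$. Then $\int_0^TD\la1$. A time is \emph{good} if $\mu(t)\in H^1$ and $D(t)\le\ell^{4\gamma}$. The other times are \emph{bad}; they have measure $\la\ell^{-4\gamma}$. If $|\nabla\zeta|+|D^2\zeta|\le C\ell^{\gamma-1}\omega(X/\LL)$, then \eqref{crude} gives
\begin{equation}\label{bad}
\int_{\rm bad}\big(|\mathcal P_\zeta|+|\mathcal Q_\zeta|\big)dt\la\int_{\rm bad}\big(\ell^\gamma\sqrt D+\ell^{\gamma-1}D\big)dt\la\ell^{-\gamma}.
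\end{equation}

\begin{lemma}\label{sep}
At good times, $\rho_--\kappa_0<\rho<\rho_++\kappa_0$ and $|\nabla\rho|\le C/\eps$ in $\Omega$.
\end{lemma}

\begin{proof}
Measure lengths in units of $\eps$. Since $0\le\rho\le1$, interpolation in \eqref{ell} bounds $\|\rho\|_{H^2}$ and $\int|\nabla\rho|^2/m$ on every unit ball. In particular $\rho$ has a uniform modulus of continuity. The function $\hat w=\eps w=G'(\rho)-\Delta\rho$ satisfies $\int m|\nabla\hat w|^2\le C\eps^2\ell^{4\gamma}$.

Suppose the first claim fails along a sequence. Within distance $1/\eps$ of an offending point there is a unit ball whose rescaled energy tends to zero. On it $\rho$ is close to a well and the mean of $\hat w$ tends to zero. Join its centre by a segment to the nearest offending point $x_0$. On a tube of fixed width around this segment we have $m\ge c$. Poincar\'e's inequality along a chain of $O(1/\eps)$ balls shows that the local mean of $\hat w$ changes by $O(\sqrt\eps\,\ell^{2\gamma})=o(1)$.

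Hence the translates of $\rho$ by $x_0$ subconverge to some $\hat\rho\in H^2_{\rm loc}$ with $|\nabla\hat\rho|^2/m(\hat\rho)\in L^1_{\rm loc}$. It solves $\Delta\hat\rho=G'(\hat\rho)$ on the component $U\ni0$ of $\{0<\hat\rho<1\}$. Let $g=(\rho_--\hat\rho)_+1_U$, and test with $\psi^2g\min\{1,(j\hat\rho-1)_+\}$. The derivative of the last factor contributes at most $C\int_{\{0<\hat\rho<2/j\}}\psi^2|\nabla\hat\rho|^2/\hat\rho$, which tends to zero as $j\to\infty$. Since $G'(\hat\rho)\le-cg$ where $g>0$, we obtain $c\int\psi^2g^2\le\int g^2|\nabla\psi|^2$. A slowly decaying exponential $\psi$ gives $g=0$. In the same way $\hat\rho\le\rho_+$ on $U$. This contradicts the choice of $x_0$.

Now $m\ge c$, so $\hat w$ is bounded in $H^1$ on unit balls. Elliptic regularity gives the gradient bound.
\end{proof}

We record four consequences, valid at good times in $\Omega$. First, by \eqref{coer}, \eqref{ell} and \eqref{ul},
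\begin{equation}\label{H1}
|\nabla w|^2+|\nabla\eta|^2\le C\dd/\LL,\qquad\int_{B(y,\xi)}\big(w^2+|\eta|^2\big)\le C\xi^2 .
\end{equation}
Second, let $p=|w|+|\eta|+\sqrt\delta|\mu|$. By \eqref{crude}, \eqref{H1} and Sobolev's inequality,
\begin{equation}\label{Lp}
\|p\|_{L^2(\Omega)}\la\ell,\qquad\|p\|_{L^s(\Omega)}\la\ell^{2/s+2\gamma}\quad(2<s<\infty).
\end{equation}
Third,
\begin{equation}\label{flux}
\begin{split}
|M\nabla\mu-M_*\nabla\tilde\mu|&\le C(|z|+\eps)\sqrt{\dd/\LL},\\
|\mu\cdot M\nabla\mu-\tilde\mu\cdot M_*\nabla\tilde\mu|&\le C(|z|+\eps)\,p\sqrt{\dd/\LL}.
\end{split}
\end{equation}
For small $|z|$ this is Taylor's formula. Otherwise each term is bounded separately, using $\sqrt{c_i}\,|\mu_i|\le|w|+C|\eta_i|$.

Fourth, the ball of radius $\eps$ around a point of $\mathcal I$ carries energy at least $c\eps$. So $\mathcal I\cap3\Omega$ is covered by $\la1/\eps$ such balls. Let $\mathcal N$ be its neighbourhood of width $\ell^{4\gamma}\eps$. Then $\mathcal N$ has area $\la\ell^{8\gamma}\eps$, and its projections $P_1,P_2$ on the axes have length $\la\ell^{4\gamma}$. Applying \eqref{ell} with a cutoff that vanishes on $\mathcal I$ gives
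\begin{equation}\label{offN}
\int_{2\Omega\setminus\mathcal N}\big(\eps^3|D^2\rho|^2+\eps|\nabla\rho|^2\big)\la\ell^{-8\gamma}.
\end{equation}

\subsection{A localized energy inequality}
The term $\mathcal Q_\zeta$ is the energy carried across the support of $\nabla\zeta$ by moving interfaces. We now show that $\zeta$ can be chosen to avoid them. Call a square $Q$ meeting $2\Omega$ \emph{visited} if $\int_Q\chi(t)\ge\ell^{-40\gamma}$ for some $t\in[0,T]$.

\begin{lemma}\label{visit}
The number of visited squares is $\la\ell^{80\gamma}$. Let $U$ be the set of points of $\Omega$ at distance at least $\ell^{1/4}$ from them. At good times, $\eps^3\int_U|D^2\rho|^2\la\ell^{-4\gamma}$.
\end{lemma}

\begin{proof}
The number of squares with $\int_{3Q}\chi(0)\ge\ell^{-40\gamma}/4$ is $\la\ell^{40\gamma}$. For any other visited square, apply \eqref{mass} to a cutoff for $Q$ in $3Q$. Since $\int_{3Q}|\varphi-\chi|\la\ell^{-3/4}$, we get $\int_0^T\!\int_{3Q}\dd\ge c\ell^{-80\gamma}/\LL$. The count follows.

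Let $0\le\psi\le1$ equal $1$ on $U$ and vanish on the visited squares and outside $2\Omega$, with $|\nabla\psi|\le C\ell^{-1/4}$. By \eqref{iso}, $\sum_Q(\int_Q\chi)^{1/2}\la1$. Hence $\int_{\{\psi>0\}}\chi\la\ell^{-20\gamma}$.

The stress tensor $\mathsf T=(\frac\eps2|\nabla\rho|^2+\eps^{-1}G)I-\eps\nabla\rho\otimes\nabla\rho$ satisfies
\begin{equation}\label{stress}
\int\mathsf T:\nabla Y=\int(\rho-\rho_\mat)\dv(wY).
\end{equation}
Take $Y=\psi h$, where $h=(h_1(x_1),h_2(x_2))$, $h_i'=1_{P_i}$ and $|h|\la\ell^{4\gamma}$. On $\mathcal N$ we have $\mathsf T:\nabla h=2G/\eps$. Elsewhere $\mathsf T:\nabla h\ge-\eps|\nabla\rho|^2$. By \eqref{offN}, the left side of \eqref{stress} is at least $2\eps^{-1}\int_{\mathcal I}\psi G-\LL^C\ell^{-8\gamma}$.

On the right side write $\rho-\rho_\mat=\theta\chi+O(\sqrt W)$. By \eqref{Lp} with $s=1/\gamma$ and by \eqref{H1}, the part with $\chi$ is $\la\ell^{-10\gamma}\ell^{6\gamma}$. For the other part we use $\|\sqrt W\|_{L^2(2\Omega)}\la\ell^{-1}$. The strips over $P_1,P_2$ have area $\la\ell^{1+4\gamma}$, so \eqref{Lp} gives $\|\dv(wY)\|_{L^2}\la\ell^{3/4+4\gamma}$.

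Therefore $\eps^{-1}\int_{\mathcal I}\psi G\la\ell^{-4\gamma}$. On $\mathcal I$ we have $\eps|\nabla\rho|^2\le CG/\eps$ by Lemma~\ref{sep}, and \eqref{ell} concludes.
\end{proof}

Let $r_0=c_0\ell/8$. The balls $B_a=B(x_a,4r_0)$ are disjoint. For $B_a\subset\Omega$ put $E_a=\int_{B_a}e$ and $D_a=\int_{B_a}\dd$. Let $\lambda_a(t)$ be the mean of $\tilde\mu$ over $B_a$ at good times, and $0$ at bad times. Let $\zeta_y$ be the logarithmic cutoff around $y$ between $\ell^{1-\gamma}$ and $r_0$.

\begin{proposition}\label{locen}
For $|y-x_a|\le r_0$ and $0\le s\le t\le T$,
\[
\int\zeta_ye(t)\le\int\zeta_ye(s)+C\int_s^t\Big(|\lambda_a|^2+\frac{D_a}\LL\Big)+\ell^{-\gamma/2}.
\]
\end{proposition}

\begin{proof}
Let $\zeta$ be radial around $y$, vanish outside $B(y,r_0)$, and satisfy $\nabla\zeta=g(|x-y|)\nabla\zeta_y$. Here $0\le g\le1$ is $1$-Lipschitz. It vanishes at $\ell^{1-\gamma}$, at $r_0$, and at all radii whose circle leaves $U$. By Lemma~\ref{visit} we can take $g=1$ outside a set of length $\la\ell^{0.33}$. Then $|\zeta-\zeta_y|\le\ell^{-1/2}$, so it suffices to estimate the right side of \eqref{id} for $\zeta$.

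Bad times are covered by \eqref{bad}. At good times, Lemma~\ref{visit} gives
\[
|\mathcal Q_\zeta|\la\eps\,\ell^{\gamma-1}\eps^{-3/2}\ell^{-2\gamma}\sqrt D=\ell^{-\gamma}\sqrt D .
\]
In $\mathcal P_\zeta$ we replace $(\mu,M,\zeta)$ by $(\tilde\mu,M_*,\zeta_y)$. We use \eqref{flux}, \eqref{Lp} with $s=4$, the bound $\|z\|_{L^4(\Omega)}\la1$, and the fact that $\nabla\zeta\ne\nabla\zeta_y$ only on an area $\la\ell^{1.33}$. The error is $\la\ell^{-1/10}\sqrt D$.

Let $f=\tilde\mu\cdot M_*\tilde\mu\ge0$, and write $\langle f\rangle_r$ for its mean on $\partial B(y,r)$. What remains is
\[
-\frac\LL2\int\nabla f\cdot\nabla\zeta_y=\frac{\pi\LL}{\ln(r_0/\ell^{1-\gamma})}\big(\langle f\rangle_{r_0}-\langle f\rangle_{\ell^{1-\gamma}}\big)\le C\langle f\rangle_{r_0}.
\]
The trace and Poincar\'e inequalities on $B_a$ give $\langle f\rangle_{r_0}\le C(|\lambda_a|^2+D_a/\LL)$.
\end{proof}

\section{Evolution of a single droplet}\label{s4}

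\subsection{The growth law}
\begin{lemma}\label{odel}
Let $v=v[\Lambda,v^0]$ with $v^0\le v_{\max}$. Then $\|\dot v\|_{L^{5/2}}\le C(1+\|\Lambda\|_{L^4})$ and
\begin{equation}\label{odeen}
\Phi(v(t))-\Phi(v^0)+\int_0^t\frac{\dot v^2}{2\pi\mathsf k}=\int_0^t\Lambda\dot v .
\end{equation}
On bounded subsets of $L^4$, the map $(\Lambda,v^0)\mapsto v\in C([0,T])$ is continuous for weak convergence of $\Lambda$, and
\begin{equation}\label{odelip}
\|v[\Lambda_1,v^0]-v[\Lambda_2,v^0]\|_{L^2(0,t)}\le C\|\Lambda_1-\Lambda_2\|_{L^1(0,t)} .
\end{equation}
\end{lemma}

\begin{proof}
For $1<s<3$, multiply \eqref{ode} by $v^{(1-s)/2}$ and use Young's inequality. This gives $\int_{\{v>0\}}v^{-s/2}\le C_s(1+\|\Lambda\|^s_{L^4})$, and hence the first bound. Multiplying by $\dot v$ gives \eqref{odeen}.

Along a bounded sequence of data the solutions are equicontinuous, and any limit solves \eqref{ode} where it is positive. Since $\dot v\le C|\Lambda|^3v$, the limit stays zero once it vanishes. This proves continuity.

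For \eqref{odelip} write $v_i=\pi R_i^2$, $\hat R=\max R_i$ and $\Delta=|R_1^3-R_2^3|$. We have $\frac d{dt}R_i^3=3\mathsf k(\Lambda_iR_i-\sigma)$ while $R_i>0$. So, also when one radius has vanished,
\[
\dot\Delta\le C|\Lambda_1-\Lambda_2|+C(|\Lambda_1|+|\Lambda_2|)\hat R^{-2}\Delta,\qquad|v_1-v_2|\le C\Delta/\hat R .
\]
As $\hat R^{-8/3}$ is integrable on $\{\hat R>0\}$, Gronwall's lemma concludes.
\end{proof}

\subsection{Structure at regular times}
We use the following case of Tonegawa's theorem \cite[Theorem~2.1]{To}. Let $-\eps\Delta\rho+\eps^{-1}G'(\rho)=w$ on a disc. Assume that $\rho$ stays in a compact subset of $(0,1)$, that the energy $\frac\eps2|\nabla\rho|^2+\eps^{-1}G$ has bounded integral, and that $w$ is bounded in $H^1$. Then, along a subsequence:
\begin{itemize}
\item the gradient and potential parts of the energy both converge to $\frac\sigma2\|V\|$, where $V$ is an integral varifold;
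\item $\varphi$ converges in $L^1$ to a characteristic function $\chi_\infty$ with $|\nabla\chi_\infty|\le\|V\|$;
\item this convergence is locally uniform off the support of $V$.
\end{itemize}

A sequence of good times is \emph{regular} for the droplet $a$, which may depend on $\eps$, if $E_a+D_a+|\lambda_a|^2$ stays bounded.

\begin{lemma}\label{clus}
Along a subsequence of any regular sequence of times, there are finitely many points $y^j$, with mutually diverging distances, and numbers $e_j,v_j>0$ with the following properties. If $0\le\zeta\le1$ is supported in $B(x_a,2r_0)$, $\|\nabla\zeta\|_\infty\to0$ and $\|\zeta\|_{L^2}=o(\ell)$, then
\begin{equation}\label{dec}
\int\zeta e=\sum_j\zeta(y^j)e_j+o(1),\qquad\int\zeta\chi=\sum_j\zeta(y^j)v_j+o(1).
\end{equation}
The mean of $b\cdot\tilde\mu$ on $B(y^j,1)$ tends to $e_j/(2v_j)$, and
\begin{equation}\label{small}
e_j\ge\Phi(v_j),\qquad\liminf\big(D_a+|\lambda_a|^2\big)\ge c\,e_j^{-2}.
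\end{equation}
Finally, there is a constant $\kappa_1>0$ such that $e_j\le(1+\kappa_1)\Phi(v_j)$ implies $e_j=\Phi(v_j)$.
\end{lemma}

We call $(y^j,e_j,v_j)$ a \emph{cluster}.

\begin{proof}
By \eqref{H1}, $\|\nabla(w,\eta)\|_{L^2(B_a)}^2\le CD_a/\LL\to0$. The means of $(w,\eta)$ on $B_a$ and on a unit ball in $B(x_a,3r_0)$ differ by at most $C\sqrt{D_a}$. By \eqref{coer}, $b\cdot\tilde\mu-\theta w$ has vanishing mean on these sets.

So around any sequence of points in $B(x_a,3r_0)$, the function $\theta w$ subconverges in $H^1_{\rm loc}$ to a constant $H$ with $H^2\le C\liminf(D_a+|\lambda_a|^2)$. The part $e-\frac\eps2|\nabla\rho|^2-\eps^{-1}G$ of the energy is at most $C\eps|\eta|^2$, and disappears locally. Tonegawa's theorem and \eqref{stress} yield $V$ and $\chi_\infty$ on $\R^2$ with
\[
\sigma\,\delta V(Y)=H\int\chi_\infty\dv Y .
\]
The mean curvature of $V$ is bounded by $|H|/\sigma$. By the monotonicity formula, each unit ball centred on the support has mass bounded below. As the mass is finite, the support is compact. By \eqref{iso}, $\chi_\infty$ has finite area $v$.

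Taking $Y=x$ shows that the energy $\sigma\|V\|(\R^2)$ equals $2Hv$. It is at least $\Phi(v)$ by the isoperimetric inequality. If $V\ne0$, it is therefore at least $c/H$. This gives \eqref{small}.

Every sequence of points of $\mathcal I$ produces a nonzero $V$. So after finitely many choices $y^j$, all of $\mathcal I\cap B(x_a,3r_0)$ lies at bounded distance from the $y^j$. Farther away, $\rho$ is within $\kappa_0$ of $\rho_\mat$, and
\[
e\le C\eps(w^2+|\eta|^2)+C\eps|\nabla\rho|^2+C\eps^3|D^2\rho|^2 .
\]
The last two terms vanish in the limit by \eqref{ell}. The first contributes at most $C\eps\|\zeta\|_{L^2}\|(w,\eta)\|_{L^4(B_a)}^2\le C\eps\ell\|\zeta\|_{L^2}\to0$. This proves \eqref{dec}.

For the last claim, scale to $v=\pi$ and consider limit objects whose masses tend to $2\pi$. Then $H\to\sigma$. By stability in the isoperimetric inequality, translates of the sets converge to the unit disc. So the varifolds converge to the unit circle with multiplicity one, and their supports converge by the density bound. By Allard's theorem \cite{Al} they are eventually simple closed $C^1$ curves. These have constant curvature, so they are circles.
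\end{proof}

\subsection{Droplets do not split}
\begin{proposition}\label{drop}
Fix $A<\infty$ and $0<\kappa<1/2$. Consider the droplets with $B_a\subset\Omega$ and
\begin{equation}\label{budget}
\int_0^T\big(E_a+D_a+|\lambda_a|^4\big)dt\le A ,
\end{equation}
and put $v_a=v[b\cdot\lambda_a,v_a^0]$. Then $\int_{B(x_a,r)}\chi(t)-v_a(t)\to0$, uniformly in $a$, in $t\le T$, and in $r\in[\ell^\kappa,\ell^{1-\kappa}]$.
\end{proposition}

\begin{proof}
Take a sequence of such droplets, translated to $x_a=0$. It suffices to find a subsequence along which the claim holds. Constants may depend on $A$. By \eqref{budget}, the times that are bad or satisfy $E_a+D_a+|\lambda_a|^2>N$ have measure at most $C/N+o(1)$. We will say that \emph{most times are regular}.

For $\kappa\le1/4$ let $g_\kappa$ be the logarithmic cutoff around $0$ between $\ell^\kappa$ and $\ell^{2\kappa}$. Let $\zeta$ be $\zeta_0$, or a translate of $g_\kappa$ by at most $\sqrt\ell$. Then $\|\zeta\|_{L^2}\le C\ell/\LL$, so \eqref{mass} and \eqref{ul} give
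\begin{equation}\label{equi}
\Big|\frac d{dt}\int\zeta\varphi\Big|\le C_\kappa\sqrt{D_a},\qquad\sup_t\int\zeta|z-b\chi|\to0 .
\end{equation}
We may thus assume that $\int\zeta_0\chi\to v\in H^1(0,T)$ uniformly. We may also assume that $\lambda_a\to\lambda_*$ weakly in $L^4$, and that $(D_a+|\lambda_a|^2)\,dt$ converges to a finite measure $\mathfrak n$.

Call a sequence of points $y$ \emph{inner} if $|y|\le\ell^{1-\kappa}$ for some $\kappa>0$. If $y$ is inner and $\zeta_0(y')\to0$, then $\zeta_y(y')\to0$. Call a time $t$ \emph{intact} if
\begin{itemize}
\item[(A)] $\int\zeta_ye(t)\le\zeta_y(0)\Phi(v(t))+o(1)$ for every inner $y$;
\item[(B)] $\int g_\kappa\chi(t)\to v(t)$ for every $\kappa$.
\end{itemize}
The time $0$ is intact. Indeed, by (i), (ii) and \eqref{iso}, all but $o(1)$ of the energy in $B(0,\ell/\LL)$ lies in $B(0,\sqrt\ell)$, and outside $B(0,\ell/\LL)$ we have $\zeta_y\to0$. An increasing limit of intact times is intact, by Proposition~\ref{locen} and \eqref{equi}. To show that all times are intact, we fix an intact $t_0$ and prove that $I=[t_0,t_0+\tau]$ consists of intact times for small $\tau$.

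\smallskip
\textbf{Step 1: the excess.} Put $\mathcal X_y(t)=\int\zeta_ye(t)-\zeta_y(0)\Phi(v(t))$ if $v(t_0)>0$, and $\mathcal X_y(t)=\int\zeta_ye(t)$ if $v(t_0)=0$. Constants may now depend on $v(t_0)$, but not on $\tau$ or $y$. By Proposition~\ref{locen},
\begin{equation}\label{modul}
\mathcal X_y(t)\le\mathcal X_y(s)+C\sqrt{t-s}+o(1)\qquad\text{for }s\le t\text{ in }I .
\end{equation}
Let $\Theta$ be the supremum over inner $y$ of $\limsup_\eps\max_I(\mathcal X_y)_+$. Then $\Theta\le C\sqrt\tau$.

Consider a regular sequence of times tending to $t\in I$, with its clusters. We may assume that $z_j=\lim\zeta_0(y^j)$ exists, and we discard the clusters with $z_j=0$. The others are inner, and $\sum z_jv_j=v(t)$.

Suppose $v(t_0)>0$. By (B) and \eqref{equi}, the clusters in $B(0,\sqrt\ell)$ have total area at least $v(t_0)-C\sqrt\tau$. Their total energy is at most $\Phi(v(t_0))+C\sqrt\tau$. Since $e_j\ge\Phi(v_j)$, the largest of them, say $j=1$, has $v_1\ge v(t_0)-C\sqrt\tau$. For small $\tau$, Lemma~\ref{clus} gives $e_1=\Phi(v_1)$. Therefore
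\[
\mathcal X_y=\sum_{j\ge2}\zeta_y(y^j)e_j-\zeta_y(0)\big(\Phi(v(t))-\Phi(v_1)\big)+o(1),
\]
where
\[
0\le\Phi(v(t))-\Phi(v_1)\le C\sum_{j\ge2}z_jv_j\le C\sqrt\tau .
\]
Taking $y=y^j$ gives $e_j\le C\sqrt\tau$ for $j\ge2$, and so $v_j\le C\sqrt\tau\,e_j$. Taking $y=0$ then gives $\sum_{j\ge2}z_je_j\le2\Theta$. Taking $y=y^j$ once more gives $e_j\le C\Theta$.

Call the clusters with $j\ge2$ \emph{secondary}. If $v(t_0)=0$, call every cluster secondary. In both cases we have found:
\begin{equation}\label{dich}
\text{every secondary cluster has }e_j\le C\Theta;\quad\text{if there is none, }\mathcal X_y\to0\text{ for all inner }y .
\end{equation}

\smallskip
\textbf{Step 2: $\Theta=0$.} Suppose not. Along a subsequence there are an inner $y$ and intervals $J=[t_1,t_2]\subset I$ with
\[
\mathcal X_y(t_1)=\Theta/4,\qquad\mathcal X_y\ge\Theta/4\ \text{ on }J,\qquad\mathcal X_y(t_2)\ge3\Theta/4 .
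\]
By \eqref{modul}, $t_1\ge t_0+c\Theta^2$ and $|J|\ge c\Theta^2$. By \eqref{dich}, every regular sequence of times in $J$ has a secondary cluster. Then \eqref{small} gives $\liminf(D_a+|\lambda_a|^2)\ge c\Theta^{-2}$. As most times are regular,
\[
c\le\limsup\int_J\big(D_a+|\lambda_a|^2\big)dt\le\mathfrak n\big((t_0,t_0+\tau]\big).
\]
This is false for small $\tau$. Hence $\Theta=0$, so (A) holds on $I$ and there are no secondary clusters. If $v(t_0)=0$, it follows that $v=0$ on $I$, and (B) holds too.

\smallskip
\textbf{Step 3: the droplet stays in place.} Let $v(t_0)>0$ and fix a small $\kappa$. Choose finitely many regular sequences of times in $I$ with gaps at most $\tau'$. At each of them there is exactly one inner cluster. Apply \eqref{equi} to $g_\kappa$ centred at this cluster. If $\tau'$ is small in terms of $\kappa$, the next cluster must lie within distance $\ell^{2\kappa}$. By (B) at $t_0$, the first one lies within $\ell^{2\kappa}$ of the origin. The number of steps is independent of $\eps$, so all these clusters lie in $B(0,\ell^{3\kappa})$. Since $\tau'$ and $\kappa$ are arbitrarily small, \eqref{equi} gives (B) on $I$.

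Thus all times are intact, and $v$ stays zero once it vanishes. By (B) and the definition of $v$, we have $\int_{B(0,r)}\chi\to v$ uniformly for $t$ and $r$ as in the statement.

\smallskip
\textbf{Step 4: the equation for $v$.} Let $q=\mathsf kM_*^{-1}b$, so that $q\cdot b=1$. Let $\zeta$ be the logarithmic cutoff around $0$ between $\ell^\kappa$ and $r_0$. Then $V=\int\zeta\,q\cdot z$ tends to $v$ uniformly, and $|\dot V|\le C\sqrt{D_a}$. At regular times, \eqref{flux} gives
\[
\dot V=\frac{2\pi\mathsf k}{1-\kappa}\big(\langle b\cdot\tilde\mu\rangle_{r_0}-\langle b\cdot\tilde\mu\rangle_{\ell^\kappa}\big)+o(1).
\]
The first mean is $b\cdot\lambda_a+o(1)$. While $v>0$, the second differs by at most $C\sqrt{\kappa D_a}+o(1)$ from the value at the cluster, which is $\Phi(v)/(2v)=\Phi'(v)$.

Integrate in time and use that most times are regular. Letting $\eps\to0$ and then $\kappa\to0$ shows that $v$ solves \eqref{ode} with $\Lambda=b\cdot\lambda_*$. By Lemma~\ref{odel}, $v_a$ has the same limit.
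\end{proof}

\section{Passing to the limit as $\eps\to0$ and proof of Theorem~\ref{main}}\label{s5}

Proposition~\ref{drop} says nothing about droplets that violate \eqref{budget}, or about new droplets far from the $x_a$. We collect these in a defect and show that it vanishes. We pass to subsequences freely.

\subsection{Typical droplets and compactness}
Set $\tilde\mu=0$ at bad times and outside $\Omega$. By \eqref{ul} and \eqref{H1}, $\tilde\mu$ is bounded in $L^\infty L^2\cap L^2H^1$ on unit balls in $X$ contained in $\Omega$. By Ladyzhenskaya's inequality it is bounded in $L^4$ there. So the left side of \eqref{budget}, summed over the $X_a$ in a unit ball, is at most $C\LL$.

Choose $A_\eps\to\infty$ and $\kappa_\eps\to0$ so slowly that Proposition~\ref{drop} remains true for $(A_\eps,\kappa_\eps/2)$, and that $r_-=\ell^{\kappa_\eps}$ exceeds every power of $\LL$. Put $r_+=\ell^{1-\kappa_\eps}$. Let $\mathcal T$ be the set of $a$ that satisfy the hypotheses of Proposition~\ref{drop} with $A_\eps$. In any fixed ball in $X$, all but $o(\LL)$ droplets belong to $\mathcal T$.

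Let $\psi_a$ be a smooth cutoff for $B(x_a,2r_+)$ in $B(x_a,3r_+)$. Define
\[
\mathcal H=\bigcup_{a\in\mathcal T}B(x_a,r_+),\qquad\psi=1-\sum_{a\in\mathcal T}\psi_a,\qquad S^\eps=\LL^{-1}\psi\chi,\qquad e^\eps_S=\LL^{-1}\int_{\mathcal H^c}\omega\,\tilde e\,dx .
\]
We regard $S^\eps(t)$ as a measure in $X$.

\begin{lemma}\label{stray}
Let $\phi\in C^1_c$ with $|\phi|\le\omega$, let $t_1<t_2$ and $0<s\le1$, and put $\bar e=e_S^\eps(t_1)+e_S^\eps(t_2)$. There is a set $F\subset\mathcal H^c$ of area $\la\ell$ such that
\[
\big|\langle S^\eps(t_2)-S^\eps(t_1),\phi\rangle\big|\le Cs\bar e+C\Big(\frac{\bar e\,(t_2-t_1)}{s\,\LL}\int_{t_1}^{t_2}\!\!\int_F\omega\dd\Big)^{1/2}+o(1).
\]
\end{lemma}

\begin{proof}
Among the squares $Q$ that meet the support of $\phi\psi$, call $Q$ large if $\int_Q\chi\ge s^2$ at $t_1$ or at $t_2$. By \eqref{iso}, the other squares contribute at most $Cs\bar e+o(1)$. Also by \eqref{iso}, the sum of $\omega$ over the centres of the large squares is at most $C\LL(\bar e+o(1))/s$.

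Let $g$ be the maximum of the logarithmic cutoffs between $\ell^{1/4}$ and $\sqrt\ell$ around these centres, and let $F$ be its support. Then $\int\omega|\nabla g|^2\le C(\bar e+o(1))/s$. Moreover $\|g\nabla(\phi\psi)\|_{L^2}$ and $\int g|\varphi-\chi|$ are $\la\ell^{-1/4}$. Apply \eqref{mass} with $\zeta=g\phi\psi$.
\end{proof}

By Lemmas~\ref{odel} and~\ref{stray} and Proposition~\ref{drop}, both $S^\eps$ and $\LL^{-1}\chi$ are asymptotically equicontinuous in time as distributions. By \eqref{mass}, so is
\[
\LL^{-1}z\,dx=\Gamma\lambda^\eps\,dX+b\,\LL^{-1}\chi\,dx .
\]
Since $\lambda^\eps(t)$ is bounded in $L^2$ on unit balls in $X$, we obtain weak limits $S(t)$ and $\lambda(t)$ for every $t$. By (i) and (iii), $S(0)=0$ and $\lambda(0)=\lambda^0$.

At good times, $|\tilde\mu+\eps\Delta\rho\,\one-\lambda^\eps|\le C\eps^{-1}|z|\sqrt W$, and the integral of the right side over $\Omega$ is $\la\ell\ll\xi^2$. So $\tilde\mu-\lambda^\eps\to0$ in distributions in $X$, uniformly over good times. Together with the bound in $L^2H^1$, this shows that $\tilde\mu\to\lambda$ strongly in $L^2_{\rm loc}(dX\,dt)$ and that the gradients converge weakly. The limit is bounded in $L^\infty L^2\cap L^2H^1\cap L^4$ on unit balls.

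For continuous $\hat\lambda$, Jensen's inequality gives
\begin{equation}\label{jens}
\limsup\frac1\LL\sum_{X_a\in\mathcal K}\|\lambda_a-\hat\lambda(X_a,\cdot)\|^2_{L^2(0,T)}\le C\|\lambda-\hat\lambda\|^2_{L^2(\mathcal K'\times(0,T))},
\end{equation}
where $\mathcal K'$ is the unit neighbourhood of $\mathcal K$. We combine this with Lemma~\ref{odel} and the bound on fourth moments. It follows that $\LL^{-1}\sum_{a\in\mathcal T}\delta_{(X_a,v_a)}$ converges, as a measure on $\R^2\times C([0,T])$ and together with its first moments, to the image of $\nu$ under $(X,v^0)\mapsto(X,v(\cdot;X,v^0))$.

In particular $\LL^{-1}\chi\rightharpoonup\overline v+S$. Using \eqref{flux} at good times and \eqref{mass} at bad times, we get
\begin{equation}\label{limeq}
\partial_t\big(\Gamma\lambda+b\,\overline v+bS\big)=M_*\Delta\lambda .
\end{equation}

\subsection{The energy inequality in the limit}
Put $e_S=\limsup e_S^\eps$. In $B(x_a,r_+)$, $a\in\mathcal T$, the energy is at least $\Phi(v_a)-o(1)$ by \eqref{iso}. On $\{|z|\le\ell^{-1/4}\}\setminus\mathcal H$ we have $W/\eps\ge(1-o(1))\frac\eps2\lambda^\eps\cdot\Gamma\lambda^\eps$. The complement of this set has locally vanishing measure in $X$. Hence, for every $t$,
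\begin{equation}\label{lowE}
\liminf\Big(\LL^{-1}\int\omega e(t)-e^\eps_S(t)\Big)\ge\int\omega\,\mathsf e(t)\,dX .
\end{equation}

Next let $\zeta$ be the logarithmic cutoff around $x_a$ between $r_-$ and $r_+$, and put $V_a=\int\zeta\,q\cdot z$. For $a\in\mathcal T$ we have $V_a-v_a\to0$ uniformly. Since $q\cdot M_*q=\mathsf k$, the Cauchy--Schwarz inequality and \eqref{mob} give
\[
\dot V_a^2\le(2\pi\mathsf k+o(1))\int_{B(x_a,r_+)}\dd .
\]
At good times, where $|z|\le\ell^{-1/4}$, we have $\dd/\LL\ge(1-o(1))\nabla\tilde\mu:M_*\nabla\tilde\mu$. Let $F$ be any space-time set outside $\mathcal H$ whose measure in $(X,t)$ tends to zero. By weak lower semicontinuity,
\[
\liminf\frac1\LL\int_{t_1}^{t_2}\!\!\int_{F^c}\omega\dd\ge\int_{t_1}^{t_2}\mathcal D\,dt,\qquad\mathcal D=\int\omega\Big(\nabla\lambda:M_*\nabla\lambda+\frac{\overline{\dot v^2}}{2\pi\mathsf k}\Big)dX .
\]
So $(\LL^{-1}\int\omega\dd)\,dt$ converges to $\mathcal D\,dt+D_S$ for a measure $D_S\ge0$ on $[0,T]$, and for all such $F$
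\begin{equation}\label{DS}
\limsup\frac1\LL\int_{t_1}^{t_2}\!\!\int_F\omega\dd\le D_S([t_1,t_2]).
\end{equation}

Now use \eqref{id}, divided by $\LL$, with the weight
\[
\zeta=\omega+\sum_{a\in\mathcal T}\psi_a\,(\omega(X_a)-\omega).
\]
It satisfies $\zeta/\omega\to1$ and $|\nabla\zeta|+|D^2\zeta|\le C\omega/\xi$, and $\xi\nabla\zeta\to\nabla_X\omega$ in measure. Bad times are negligible by \eqref{bad}. By \eqref{crude} with the weight $\sqrt\omega$, the region $|X|>N$ contributes at most $Ce^{-N/2}$. By \eqref{flux},
\[
\LL^{-1}\int_0^t\mathcal P_\zeta\to-\int_0^t\!\!\int\lambda\cdot M_*\nabla\lambda\cdot\nabla\omega .
\]
In $\mathcal Q_\zeta$, the term with $D^2\zeta$ tends to zero. So does the part outside $\mathcal N$, by \eqref{offN}. Since $\nabla\zeta=0$ on the balls $B(x_a,2r_+)$, $a\in\mathcal T$, estimate \eqref{ell} bounds the rest of $\LL^{-1}\mathcal Q_\zeta$ by
\[
C\Big(\LL^{-1}\int_{\mathcal N\setminus\mathcal H}\omega\dd\Big)^{1/2}\big(e^\eps_S+o(1)\big)^{1/2}.
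\]

For a function $f(X,t)$ write
\[
\mathcal B_t(f)=\Big[\frac12\int\omega f\cdot\Gamma f\Big]_0^t+\int_0^t\!\!\int\nabla(\omega f):M_*\nabla f .
\]
Combining the above with (iii), \eqref{lowE}, \eqref{DS} and \eqref{odeen}, we obtain for every $t$
\begin{equation}\label{limen}
\mathcal B_t(\lambda)+\int_0^t\!\!\int\omega\,b\cdot\lambda\,\partial_t\overline v+e_S(t)+D_S([0,t))\le C\Big(D_S([0,t])\int_0^te_S\Big)^{1/2}.
\end{equation}

\subsection{The defect vanishes}
Let $\lambda^\flat$ solve
\[
\Gamma\partial_t\lambda^\flat-M_*\Delta\lambda^\flat=-b\,\partial_t\overline v,\qquad\lambda^\flat(0)=\lambda^0 .
\]
After a linear change of variables these are $n$ heat equations. By Lemma~\ref{odel}, the right side is bounded in $L^4_XL^{5/2}_t$ on unit balls. Hence $\partial_t\lambda^\flat$ and $\nabla\lambda^\flat$ are in $L^2(\omega\,dX\,dt)$.

The heat kernel, extended by zero to negative times, lies in $L^{4/3}_XL^{5/3}_t$ for bounded times and has Gaussian tails. By scaling, its time increments of step $\tau$ have norm $O(\tau^{7/20})$ in this space. So $\lambda^\flat$ is bounded and continuous, and it is H\"older continuous in time with exponent $7/20$, uniformly in $X$.

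Put $\lambda^\sharp=\lambda-\lambda^\flat$. By \eqref{limeq}, $\partial_t(\Gamma\lambda^\sharp+bS)=M_*\Delta\lambda^\sharp$ with zero initial value. Insert $\lambda=\lambda^\flat+\lambda^\sharp$ in \eqref{limen}, and use the equation for $\lambda^\flat$ tested with $\omega\lambda^\flat$ and with $\omega\lambda^\sharp$. The first two terms of \eqref{limen} become $\mathcal B_t(\lambda^\sharp)-\mathcal J_t(\lambda^\flat)$, where
\[
\mathcal J_t(f)=-\int\omega f\cdot\Gamma\lambda^\sharp(t)+\int_0^t\!\!\int\big(\omega\,\partial_tf\cdot\Gamma\lambda^\sharp-\nabla(\omega f):M_*\nabla\lambda^\sharp\big).
\]
For smooth $f$, the equation for $\lambda^\sharp$ identifies $\mathcal J_t(f)$ as the limit of the Riemann sums
\[
\sum_k\big\langle S(t_{k+1})-S(t_k),\,\omega\,b\cdot f(t_k)\big\rangle .
\]

Fix a time $t_*$ that is not an atom of $D_S$, and put
\[
Y=\sup_{t\le t_*}\Big(e_S+\int\omega|\lambda^\sharp|^2\Big)+D_S([0,t_*])+\int_0^{t_*}\!\!\int\omega|\nabla\lambda^\sharp|^2<\infty .
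\]
Let $\|\cdot\|$ denote the total variation with weight $\omega$. Divide $[0,t]$, where $t\le t_*\le1$, into intervals of length $\tau$. Apply Lemma~\ref{stray} with $s=\tau^{2/3}$, together with \eqref{DS}. The Cauchy--Schwarz inequality gives
\[
\sum_k\|S(t_{k+1})-S(t_k)\|\le CY\Big(\frac{ts}\tau+\sqrt{\frac ts}\Big)\le CY\sqrt t\,\tau^{-1/3}.
\]
We now argue as for the Young integral \cite{Yo}. The Riemann sum for the trivial partition is at most $CYt^{1/6}\|f\|_\infty$. Halving the step $\tau$ changes the sum by at most $CY\sqrt t\,\tau^{7/20-1/3}$ times the H\"older constant of $f$. Since $7/20>1/3$, these changes are summable. Approximating $\lambda^\flat$ by smooth functions, we get $|\mathcal J_t(\lambda^\flat)|\le Ct^{1/6}Y$.

Thus \eqref{limen} gives $Y\le Ct_*^{1/6}Y$, and $Y=0$ for small $t_*$. On an interval where $Y=0$ we also have $S=0$. The same estimates then apply from its endpoint, with the same constants. Since $T$ was arbitrary, we conclude that on $[0,T]$
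\[
e_S=0,\qquad D_S=0,\qquad S=0,\qquad\lambda=\lambda^\flat .
\]

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{main}]
We have shown that $\lambda$ is a bounded continuous solution of \eqref{LS}. Let $\lambda_1,\lambda_2$ be two bounded solutions. Then $f=\int_0^t(\lambda_1-\lambda_2)$ solves
\[
\Gamma\partial_tf-M_*\Delta f=-b(\overline v_1-\overline v_2).
\]
Test with $\omega\,\partial_tf$ and use \eqref{odelip}. In the norm of $L^2(\omega\,dX\,dt)$ on $(0,t)$ this gives
\[
\|\lambda_1-\lambda_2\|\le C\|\overline v_1-\overline v_2\|\le C\sqrt t\,\|\lambda_1-\lambda_2\| .
\]
So the solutions agree for a short time, and by iteration on $[0,T]$. In particular the whole family converges, and (b) holds.

For $a\in\mathcal T$, statement (a) follows from Proposition~\ref{drop}, Lemma~\ref{odel}, and \eqref{jens} with $\hat\lambda=\lambda$. For the $o(\LL)$ other droplets, \eqref{equi} bounds each term by $C+C(\int_0^TD_a)^{1/2}$. Their sum is $o(\LL)$ by the Cauchy--Schwarz inequality.

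The energy identity of the previous subsections, now without defects, gives $\LL^{-1}\int\omega e(t)\to\int\omega\,\mathsf e(t)$. The lower bound \eqref{lowE} holds, without $e_S^\eps$, for any nonnegative test function in place of $\omega$. Together these give (c).

Finally, consider admissible solutions. For fixed $\eps$, the approximations converge weakly in $L^2$ at each time, and their densities $\rho$ converge in $C([0,T];L^2)$. Moreover
\[
|\chi(u)-\chi(u')|\le C\big(W(u)+W(u')+|\rho-\rho'|^2\big).
\]
So (a) and (b) follow by choosing $\delta=\delta(\eps)$ small enough. The upper bound in (c) follows from lower semicontinuity of the energy. The lower bound follows from (a), (b) and \eqref{iso}, as in \eqref{lowE}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take $\nu$ independent of $X$ and uniform on $[0,\pi]$, and take $\lambda^0$ a constant multiple of $\Gamma^{-1}b$. By uniqueness $\lambda$ is independent of $X$, so it remains such a multiple. Put $s=v/\pi$. After multiplying time, $\Lambda=b\cdot\lambda$, and the density $f(t,s)$ of sizes by constants, the system is
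\[
\dot s=\Lambda-s^{-1/2},\qquad\Lambda+\int sf\,ds=\text{const}.
\]
We choose $f(0,\cdot)=10\cdot1_{[0,1]}$ and $\Lambda(0)=2$, so that the constant is $7$.

Let $s_*$ be the largest size and $N=\int f\,ds$. Along a characteristic, $f=10\exp(-\frac12\int_0^ts^{-3/2})$. Hence $f$ increases with $s$ on $(0,s_*)$, and therefore
\[
\tfrac12Ns_*\le\int sf\le Ns_*,\qquad Ns_*^{-1/2}\le\int s^{-1/2}f\le2Ns_*^{-1/2}.
\]
Since $\dot\Lambda=\int(s^{-1/2}-\Lambda)f$, the quantity $y=\Lambda\sqrt{s_*}$ satisfies
\[
N(1-y)\le\dot y-\frac{y(y-1)}{2s_*^{3/2}}\le N(2-y).
\]
The left inequality keeps $y\ge1$, so $s_*$ is nondecreasing. While $y\le3$ we have $4\le\int sf\le7$, and so $N\ge4/s_*$. Thus $\dot y<0$ when $y=3$, and $1\le y\le3$ for all times.

It follows that $\mathsf e$ is comparable to $s_*^{-1/2}$. From $\dot s_*\le2s_*^{-1/2}$ we get $s_*\le(1+3t)^{2/3}$, which is the lower bound. For the upper bound let $\tau=\int_0^ts_*^{-3/2}$. Then
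\[
4\le Ns_*\le f(t,s_*)s_*^2=10e^{-\tau/2}s_*^2 .
\]
So $\dot\tau\le Ce^{-3\tau/8}$, and $\tau\le C\ln(2+t)$. Since $s_*$ is nondecreasing, $t\,s_*^{-3/2}\le\tau$, which is the upper bound.
\end{proof}

\end{document}
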